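# Surfaces of degree $d$ with $7d^3/16$ nodes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 3$ we construct a surface of degree $d$ in $\mathbb P^3$ with $\frac7{16}d^3-O(d^2)$ nodes and no other singularities. The previous best leading coefficient was Chmutov's $\frac5{12}$ (1992), and Miyaoka's upper bound is $\frac49$. The same construction raises the asymptotic records for nodal hypersurfaces in $\mathbb P^4$, for $A_j$-singularities with $j\ge3$, and for the total Milnor number of surfaces with simple singularities. It also shows that Miyaoka's inequality is asymptotically sharp for surfaces in $\mathbb P^3$ with cusps and ordinary triple points.

## 1. Introduction

We work over $\mathbb C$. A *node* is an $A_1$-singularity and a *cusp* is an $A_2$-singularity.

### 1.1. Known results

Which sets of simple (ADE) singularities can a surface of degree $d$ in $\mathbb P^3$ have? For $d=4$ the theory of K3 surfaces gives a complete answer. The list is due to Urabe and Yang, and Güneş Aktaş [GA] completed the classification up to equisingular deformation.

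In higher degree even the maximal number $\nu(d)$ of nodes on a nodal surface is known only for $d\le6$. Miyaoka [Mi] proved
$$\nu(d)\le\tfrac49\,d(d-1)^2 .$$
The best known general lower bound is
$$\nu(d)\ \ge\ \Big\lfloor \frac d2\Big\rfloor\binom d2+\Big\lfloor\frac{d-1}2\Big\rfloor\Big\lfloor\frac{d^2-3d+3}{3}\Big\rfloor=\frac5{12}d^3-O(d^2).\tag{1}$$
It is due to Chmutov [Ch], with an improvement by $\lfloor (d-1)/2\rfloor$ for $3\mid d$ due to Escudero [E1]. Sporadic surfaces do better for $4\le d\le10$ and $d=12$. The coefficient $5/12$ has not been improved since 1992. Catanese [Ca, Introduction] asks where the lower and upper limits of $\nu(d)/d^3$ lie in $[\frac5{12},\frac49]$.

The related records are as follows.

* **Nodal hypersurfaces in $\mathbb P^4$.** Chmutov's construction gives $\frac7{18}d^4+O(d^3)$ nodes (see [Ch, La, E1]). Varchenko's upper bound [Va] is $\frac{11}{24}d^4+O(d^3)$.
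* **$A_j$-singularities.** Labs [La] constructed surfaces with $\frac{3j+2}{6j(j+1)}d^3+O(d^2)$ points of type $A_j$. Escudero's refinements [E2] affect lower-order terms.
* **Total Milnor number.** For a surface with simple singularities this is less than $h^{1,1}\sim\frac23d^3$. The best general value I know is $\frac12d(d-1)^2$ (see [Ca, Introduction]). It is attained by the cyclic $d$-fold cover of the plane branched along $d$ general lines.

### 1.2. New results

**Theorem A.** *For every $d\ge3$ there is a surface of degree $d$ in $\mathbb P^3$ whose singular locus consists of exactly $N(d)$ nodes, where*
$$N(d)=\begin{cases}\frac1{16}(d-1)(7d^2-16d+17),& d\text{ odd},\\[3pt] \frac1{16}(7d^3-22d^2+40d-32),& d\text{ even}.\end{cases}$$
*In particular, $\liminf \nu(d)/d^3\ge 7/16$.*

The interval $[\frac{60}{144},\frac{64}{144}]$ in Catanese's question thus shrinks to $[\frac{63}{144},\frac{64}{144}]$. The number $N(d)$ exceeds (1) for all $d\ge10$. It is a new record for $d=11$ and for every $d\ge13$.

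| $d$ | 11 | 13 | 14 | 15 | 16 | 17 | 18 |
|---|---|---|---|---|---|---|---|
| previous record | 425 | 732 | 949 | 1162 | 1450 | 1728 | 2105 |
| $N(d)$ | **430** | **744** | **964** | **1183** | **1478** | **1768** | **2149** |
| Miyaoka's bound | 488 | 832 | 1051 | 1306 | 1600 | 1934 | 2312 |

**Theorem B.** *For every $d\ge3$ there is a hypersurface of degree $d$ in $\mathbb P^4$ whose only singularities are nodes, and whose number of nodes is at least*
$$\binom d2^2+\frac14\binom{2d-2}4=\frac5{12}d^4-O(d^3).$$

**Theorem C.**

1. *For every $d\ge4$ there is a surface of degree $d$ in $\mathbb P^3$ whose singularities are $\binom d2$ points of type $A_{d-1}$ and at least $\frac12\binom{d-1}3$ nodes. Its total Milnor number, and hence the Picard number of its minimal resolution, is at least $\frac7{12}d^3-O(d^2)$.*
2. *Fix $j\ge3$. For all large $d$ there is a surface of degree $d$ in $\mathbb P^3$ with $c_jd^3+O(d^2)$ singular points, all of type $A_j$, where*
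$$c_3=\frac5{32},\qquad c_j=\frac1{2(j+1)}+\frac1{16j}+\frac1{4j(j+1)^2}\quad(j\ge4).$$
*For every $j\ge3$, $c_j$ is larger than Labs's coefficient.*

For $d=4$, part 1 gives the maximizing quartic with singularities $6A_3+A_1$, the first entry in the table of maximizing families in [GA].

Miyaoka's bound for nodes is a special case of the orbifold inequality $K^2\le3e_{\rm orb}$ ([Mi]; see [Lan] for log canonical singularities). Let $X\subset\mathbb P^3$ have degree $d\ge4$ and only simple singularities and ordinary triple points. The inequality then reads
$$W(X):=\sum_{p\in \operatorname{Sing}X}\Big(\mu_p+1-\frac1{|G_p|}\Big)\ \le\ \frac23\,d(d-1)^2. \tag{2}$$
Here $\mu_p$ is the Milnor number and $G_p$ is the local fundamental group. A node contributes $\frac32$, a cusp $\frac83$, and an ordinary triple point $9$.

**Theorem D.** *Inequality (2) is asymptotically sharp. There are surfaces $X_d\subset\mathbb P^3$ of every degree $d\ge4$, with only cusps and ordinary triple points, such that $W(X_d)/d^3\to\frac23$.*

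Whether $\nu(d)/d^3\to\frac49$ remains open, and I do not improve Labs's bound for cusps.

### 1.3. The idea

View $\mathbb P^3$ as the space of unordered triples of points of $\mathbb P^1$. If $\varphi$ is a rational function of degree $d$, then
$$\varphi(x)\,\varphi(y)\,\varphi(z)=1$$
defines a surface of degree $d$. For Theorem A, we take $\varphi$ with about $d/2$ simple critical points over each of $0,1,\omega,\omega^2$, where $\omega=e^{2\pi i/3}$.

A double zero of $\varphi$ together with two poles gives a node. There are about $d^3/4$ such nodes. Three of the other critical points give a node when their critical values have product $1$. Since these values form a group of order 3, this happens for about one third of all triples. That gives about $\frac13\cdot\frac16\left(\frac{3d}2\right)^3=\frac3{16}d^3$ further nodes.

Nodes of the first kind are those of the classical surfaces "square = product of planes" of Rohn and B. Segre (see [La]). Producing nodes from coincidences among critical values is Chmutov's idea, and Labs used Riemann's existence theorem for this purpose. Symmetric products of rational maps are familiar in complex dynamics (Ueda; see [GHK]). The new step is to replace Chmutov's sum of polynomials in separate variables by a symmetric product of rational functions.

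## 2. The hypersurfaces and their singularities

Let $n\ge3$. Identify $\mathbb P^n$ with the space of nonzero binary forms $f$ of degree $n$ up to scale. Equivalently, $\mathbb P^n=\operatorname{Sym}^n\mathbb P^1$ is the space of effective divisors $D=x_1+\dots+x_n$ on $\mathbb P^1$. We use two standard facts.

**(F1)** For $a\in\mathbb P^1$, the divisors containing $a$ form the hyperplane $f(a)=0$. The linear forms $f\mapsto f(a)$ for at most $n+1$ distinct points $a$ are linearly independent (Vandermonde).

**(F2)** Let $D=\sum n_x\,x$, with distinct points $x$, and choose a local coordinate $u_x$ centred at each $x$. A divisor near $D$ has $n_x$ points near $x$. Let $p_{x,k}$ be the sum of the $k$-th powers of their $u_x$-coordinates. Then the functions $p_{x,k}$ with $1\le k\le n_x$ form a holomorphic coordinate system on $\mathbb P^n$ at $D$.

Let $\varphi$ be a rational function of degree $d$ **with simple poles** $b_1,\dots,b_d$. Let $a_i$ be its distinct zeros and $m_i$ their multiplicities. Choose an affine coordinate $t$ such that $t=\infty$ is neither a zero nor a pole, and write
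$$\varphi(t)=\lambda\,\frac{\prod_i(t-a_i)^{m_i}}{\prod_j(t-b_j)} .$$
Regard $f$ as a polynomial in $t$ of degree at most $n$. For $c\in\mathbb C^*$ define
$$X_n(\varphi,c)=\Big\{[f]\in\mathbb P^n:\ \lambda^n\prod_i f(a_i)^{m_i}=c\prod_j f(b_j)\Big\}.\tag{3}$$
Since $\sum m_i=d$, this is a hypersurface of degree $d$.

If the divisor $x_1+\dots+x_n$ of $f$ contains no zero or pole of $\varphi$, then
$$\lambda^n\,\frac{\prod_i f(a_i)^{m_i}}{\prod_j f(b_j)}=\varphi(x_1)\cdots\varphi(x_n).\tag{4}$$
For $f=\prod_k(t-x_k)$ this follows by substitution. When some $x_k=\infty$ it follows by continuity.

Write $e_x$ for the ramification index of $\varphi$ at $x$.

**Proposition 1.** *Let $X=X_n(\varphi,c)$ and $D\in\mathbb P^n$.*

(a) *Suppose that the support of $D$ contains exactly $r$ zeros $a_1,\dots,a_r$ and exactly $s$ poles of $\varphi$, with $r+s>0$. Then $D\in X$ if and only if $r,s\ge1$. In that case $X$ is given near $D$ by*
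$$u_1^{m_1}\cdots u_r^{m_r}=v_1\cdots v_s ,$$
*where the $u_i$ and $v_j$ are part of a coordinate system centred at $D$.*

(b) *Suppose that $D=\sum n_x\,x$ contains no zero or pole of $\varphi$. Then $D\in X$ if and only if $\prod\varphi(x)^{n_x}=c$. In that case, for suitable coordinates $u_x$ in (F2), $X$ is given near $D$ by*
$$\sum_{x\in\operatorname{supp}D}p_{x,e_x}=0 .$$
*The point $D$ is singular if and only if $e_x>n_x$ for every $x\in\operatorname{supp}D$. If $D=x_1+\dots+x_n$ is reduced, the local equation is*
$$u_1^{e_{x_1}}+\dots+u_n^{e_{x_n}}=0 .$$

*Proof.* (a) The left side of (3) vanishes at $D$ exactly when $r\ge1$, and the right side exactly when $s\ge1$. This proves the first claim.

Number the poles so that $D$ contains $b_1,\dots,b_s$. In an affine chart around $D$, put $u_i=f(a_i)$ for $i\le r$ and $v_j=f(b_j)$ for $j\le s$. By (F1) these are part of a coordinate system. All other factors in (3) are units at $D$, and we absorb them into $v_1$.

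(b) The first claim is (4). At $x\in\operatorname{supp}D$, take the branch of $\log(\varphi/\varphi(x))$ that vanishes at $x$. It vanishes to order $e_x$, so it equals $u_x^{e_x}$ for some local coordinate $u_x$. Dividing (4) by $c$ and taking the logarithm gives the stated equation.

Its summands depend on disjoint sets of coordinates. If $e_x\le n_x$ for some $x$, then $p_{x,e_x}$ is itself a coordinate, and $X$ is smooth at $D$. If $e_x>n_x$, then $p_{x,e_x}$ is a weighted homogeneous polynomial of weight $e_x$ in $p_{x,1},\dots,p_{x,n_x}$, which have weights $1,\dots,n_x$. It therefore has no linear term. If this holds for every $x$, the point $D$ is singular. ∎

We use the following consequence for surfaces.

**Corollary 2.** *The singular points of $X_3(\varphi,c)$ are exactly the following.*

(I) *The divisors $a+b+b'$, where $a$ is a zero of multiplicity $m\ge2$ and $b\ne b'$ are poles. Each has type $A_{m-1}$, and there are $\binom d2$ of them for each such $a$.*

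(II) *The divisors $\sum n_x\,x$ of degree 3, containing no zero or pole, such that $n_x<e_x$ for every $x$ in the support and $\prod\varphi(x)^{n_x}=c$.*

*Proof.* In Proposition 1(a) we have $r+s\le3$. If $s=1$, the point is smooth. Otherwise $r=1$ and $s=2$, and the equation is $u^m=v_1v_2$. The remaining points are covered by Proposition 1(b). ∎

In particular, the singularities of $X_3(\varphi,c)$ are isolated. The same will hold for the threefolds in Theorem B. A hypersurface of dimension at least 2 with isolated singularities is reduced and irreducible.

## 3. Rational functions with prescribed critical values

The *index* of a permutation $g\in S_d$ is $d$ minus its number of cycles, fixed points included. Call $(g_1,\dots,g_r)$ a *genus zero tuple* in $S_d$ if

* the $g_i$ generate a transitive group,
* $g_1\cdots g_r=1$, and
* their indices sum to $2d-2$.

Riemann's existence theorem (see [LZ, Chapter 1]) and the Riemann–Hurwitz formula give the following statement.

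> Given a genus zero tuple and any distinct points $w_1,\dots,w_r\in\mathbb P^1$, there is a rational function of degree $d$ whose ramification indices over $w_i$ are the cycle lengths of $g_i$, and which is unramified over all other points.

We say that $g_i$ is *placed over* $w_i$. If all the $w_i$ are finite, the poles are simple.

**Lemma 3.** *Let $d\ge3$, and let*
$$\sigma=(1\,2)(3\,4)\cdots,\qquad \tau=(2\,3)(4\,5)\cdots$$
*be the involutions in $S_d$ with $\lfloor d/2\rfloor$ and $\lfloor(d-1)/2\rfloor$ transpositions respectively. Then $(\sigma,\sigma,\tau,\tau)$ is a genus zero tuple.*

*Proof.* The product is $1$. For each $i<d$, one of $\sigma,\tau$ exchanges $i$ and $i+1$, so the group is transitive. The indices sum to $2\lfloor d/2\rfloor+2\lfloor(d-1)/2\rfloor=2d-2$. ∎

## 4. Nodes

### Proof of Theorem A

Put $k=\lfloor d/2\rfloor$ and $l=\lfloor(d-1)/2\rfloor$. Let $\varphi$ be obtained by placing $(\sigma,\sigma,\tau,\tau)$ over $(0,1,\omega,\omega^2)$. Its poles are simple and all its critical points have $e_x=2$. It has $k$ critical points over each of $0$ and $1$, and $l$ over each of $\omega$ and $\omega^2$.

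Let $X=X_3(\varphi,1)$ and apply Corollary 2. There are $k\binom d2$ singular points of kind (I), all of them nodes.

The singular points of kind (II) are the sets of three distinct critical points whose values have product $1$. By Proposition 1(b), each has local equation $u_1^2+u_2^2+u_3^2=0$ and so is a node. Three cube roots of unity have product $1$ exactly when they are all different or all equal. Hence $X$ has exactly
$$k\binom d2+kl^2+\binom k3+2\binom l3 \tag{5}$$
singular points, all of them nodes.

* If $d=2k+1$, then $l=k$ and (5) equals $\frac12(7k^3-k^2+2k)$.
* If $d=2k$, then $l=k-1$ and (5) equals $\frac12(7k^3-11k^2+10k-4)$.

In both cases this is $N(d)$. ∎

The first terms of (5) and (1) agree. Their difference is at least $\frac16k(k-1)(k-4)$ for $d=2k+1$, and at least $\frac16(k-1)(k^2-6k+6)$ for $d=2k$. Both quantities are positive for $k\ge5$, as claimed in §1.2.

**Example.** For $d=3$ take $\varphi(t)=3t^2/(2t^3+1)$, whose critical points are $0,1,\omega,\omega^2$. In the elementary symmetric functions $s_1,s_2,s_3$ of $x,y,z$, the surface is
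$$27s_3^2=(2s_3+1)^3+2s_1^3+4s_2^3-6s_1s_2(2s_3+1).$$
It has three nodes in the plane $s_3=0$ and a fourth at $(0,0,1)$, which is the triple $\{1,\omega,\omega^2\}$. This is Cayley's cubic.

**Equations over $\mathbb Q$.** Let $E$ be the elliptic curve $y^2=x^4-x$ with origin $(0,0)$. The function $x$ is the quotient map by $\pm1$, and it is branched over $0,1,\omega,\omega^2$. For odd $m\ge3$, define the Lattès map $\varphi=P/Q\in\mathbb Q(t)$ by $x(mT)=\varphi(x(T))$.

This map has degree $d=m^2$. Its critical points are the $x(T)$ with $mT\in E[2]$ and $T\notin E[2]$. They are simple, and $(d-1)/2$ of them lie over each branch value. So in these degrees the surface of Theorem A can be taken to be
$$\operatorname{Res}(f,P)=\operatorname{Res}(f,Q),$$
where $f$ is a variable binary cubic and $P,Q$ are viewed as binary forms of degree $d$.

### Proof of Theorem B

Let $\varphi$ be obtained by placing $(\sigma,\sigma,\tau,\tau)$ over $(1,i,-1,-i)$. Now both the zeros and the poles are simple, and there are $2d-2$ critical points, each with $e_x=2$. Let $X=X_4(\varphi,c)$ with $c^4=1$.

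In Proposition 1(a) we have $r+s\le4$. The point is smooth if $r=1$ or $s=1$. If $r=s=2$, the equation is $u_1u_2=v_1v_2$, which is a node. There are $\binom d2^2$ such points.

By Proposition 1(b), the other singular points are the sets of four distinct critical points whose values have product $c$. Each has local equation $u_1^2+\dots+u_4^2=0$. Every set of four critical points has a fourth root of unity as its product of values. So some $c$ occurs for at least $\frac14\binom{2d-2}4$ sets.

The leading coefficient of the total is $\frac14+\frac14\cdot\frac{16}{24}=\frac5{12}$. ∎

## 5. Other singularities

We need two more ways to produce genus zero tuples.

**Adding a sheet.** Given a genus zero tuple in $S_d$, regard it as a tuple in $S_{d+1}$ and append the transposition $(d\ \,d{+}1)$ twice. The result is a genus zero tuple in $S_{d+1}$.

**Joining two lists.** We use the following theorem of Thom ([Th]; see also [EKS]): if a list of cycle types in $S_d$ has total index $d-1$, then there are permutations of these types whose product is a $d$-cycle. Given two such lists, conjugate the second set of permutations so that the two $d$-cycles are mutually inverse. The concatenation is then a genus zero tuple.

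### Proof of Theorem C(1)

Take $\varphi=1/T_d$, where $T_d$ is the Chebyshev polynomial. It has simple poles, one zero of multiplicity $d$, and $d-1$ further critical points, all simple and with values $\pm1$.

For one choice of $c=\pm1$, at least half of the triples of these critical points have values with product $c$. By Corollary 2 and Proposition 1(b), the singularities of $X_3(\varphi,c)$ are $\binom d2$ points of type $A_{d-1}$ and at least $\frac12\binom{d-1}3$ nodes. The total Milnor number is at least
$$(d-1)\binom d2+\frac12\binom{d-1}3=\frac7{12}d^3-O(d^2).$$
The exceptional curves are independent in the Néron–Severi group of the minimal resolution, which gives the bound on the Picard number. ∎

### Proof of Theorem C(2)

Suppose that $\varphi$ has degree $d$ and that its critical points are exactly the following:

* $p$ points with $e_x=j+1$ over $0$;
* $q$ points with $e_x=j+1$ over $2$;
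* $s_+$ points with $e_x=2$ over $1$, and $s_-$ such points over $-1$;
* some further points whose critical values are odd primes.

Consider $X_3(\varphi,2)$. A product of three critical values equals $2$ only if the values are $(1,1,2)$ or $(-1,-1,2)$. In a singular divisor of kind (II), a point with $e_x=2$ cannot be repeated. So all these divisors are reduced, with local equation $u_1^2+u_2^2+u_3^{j+1}=0$. The singular points of kind (I) also have type $A_j$. Thus $X_3(\varphi,2)$ has exactly
$$p\binom d2+q\left[\binom{s_+}2+\binom{s_-}2\right] \tag{6}$$
singular points, all of type $A_j$. It remains to construct $\varphi$.

*The case $j\ge4$.* Put
$$p=\Big\lfloor\frac d{j+1}\Big\rfloor,\qquad s_-=d-1-jp,\qquad s_+=\Big\lfloor\frac d2\Big\rfloor,\qquad q=\Big\lfloor\frac{d-1-s_+}j\Big\rfloor .$$
Form two lists of cycle types.

* The first list consists of the type with $p$ cycles of length $j+1$ and the type with $s_-$ transpositions.
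* The second list consists of the type with $s_+$ transpositions, the type with $q$ cycles of length $j+1$, and $d-1-s_+-jq$ copies of the type of a single transposition.

For large $d$ all these types exist in $S_d$, and each list has total index $d-1$. Join the two lists. Place the resulting permutations, in order, over $0,-1,1,2$ and distinct odd primes.

Up to bounded errors, $p=s_-=\frac d{j+1}$, $s_+=\frac d2$ and $q=\frac d{2j}$. So (6) equals $c_jd^3+O(d^2)$. Labs's coefficient is $\frac1{2(j+1)}+\frac1{3j(j+1)}$. With $m=j+1$, the coefficient $c_j$ exceeds it by
$$\frac{3m^2-16m+12}{48\,j\,m^2},$$
which is positive for $m\ge5$.

*The case $j=3$.* Let $k=\lfloor d/4\rfloor\ge2$. Let $\psi$ be the function of degree $2k$ obtained by placing $(\sigma,\sigma,\tau,\tau)$ over $(0,\infty,1,-1)$.

The function $\psi^2$ has degree $4k$ and exactly three critical values. It has $k$ points with $e_x=4$ over each of $0$ and $\infty$, and $2k-2$ points with $e_x=2$ over $1$. Take its monodromy triple and add $d-4k$ sheets. Place the three original permutations over $0,2,1$ respectively, and the new ones over distinct odd primes.

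Then $p=q=k$, $s_+=2k-2$ and $s_-=0$. So (6) equals $\left(\frac18+\frac1{32}\right)d^3+O(d^2)$. Finally, $\frac5{32}$ is larger than Labs's $\frac{11}{72}$. ∎

### Proof of Theorem D

Let $m$ be the largest integer prime to $3$ with $m^2\le d$, and write $m^2=3k+1$. Then $k=d/3+O(\sqrt d)$.

On the ring $\mathbb Z[\omega]/(m)$, which has $m^2$ elements, consider the permutations
$$g_1(z)=\omega z,\qquad g_2(z)=\omega z+1,\qquad g_3=(g_1g_2)^{-1}.$$
Each is affine with linear part $\omega$. Since $1-\omega$ is invertible modulo $m$, each has exactly one fixed point and $k$ cycles of length 3. The group they generate contains the translations by $1$ and by $\omega$, so it is transitive. The indices sum to $6k=2m^2-2$. Hence $(g_1,g_2,g_3)$ is a genus zero tuple.

Add $d-m^2$ sheets. Place $g_1,g_2,g_3$ over $0,1,-1$, and the new transpositions over distinct odd primes. Let $\varphi$ be the resulting function and put $X_d=X_3(\varphi,1)$.

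A product of three critical values equals $1$ only if the values are $(1,1,1)$ or $(1,-1,-1)$. By Corollary 2 and Proposition 1(b), the singular points of $X_d$ are the following.

* There are $k\binom d2$ cusps of kind (I).
* There are $\binom k3+k\binom k2$ reduced divisors of kind (II). Their local equation is $u_1^3+u_2^3+u_3^3=0$, so they are ordinary triple points.
* There are $k(2k-1)$ divisors $2x+y$, where $x\ne y$ are critical points with $\varphi(x)=\pm1$ and $\varphi(y)=1$. In two variables the power sums satisfy $p_3=\frac12p_1(3p_2-p_1^2)$. So the local equation is $\frac12p_1(3p_2-p_1^2)+u^3=0$, which is a cusp.

A divisor $3x$ on $X_d$ is a smooth point, because $e_x\le3$.

Thus $X_d$ has $\frac16d^3+o(d^3)$ cusps, $\frac2{81}d^3+o(d^3)$ ordinary triple points, and no other singularities. Therefore
$$\frac{W(X_d)}{d^3}\longrightarrow\frac83\cdot\frac16+9\cdot\frac2{81}=\frac23 .\qquad∎$$
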